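\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bP{\mathbb P}\def\bQ{\mathbb Q}
\def\mC{\mathcal C}\def\mS{\mathcal S}\def\mE{\mathcal E}\def\mA{\mathcal A}
\def\kt{\mathfrak t}\def\del{\partial}\def\ddb{i\partial\bar\partial}
\def\bfD{\mathbf D}

\begin{document}

\title[Scalar-flat metrics on resolutions of toric cones]{Existence of scalar-flat K\"ahler metrics on resolutions of toric cones}
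\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every toric Sasaki metric of constant scalar curvature in dimension at least $5$ is, after a transversal homothety, the link at infinity of a complete scalar-flat K\"ahler metric on every toric resolution of its cone, in every K\"ahler class. No stability condition on the resolution is needed. In particular, every K\"ahler class on a toric resolution of an isolated abelian quotient singularity contains a scalar-flat ALE metric, in all dimensions. It follows that compact orbifolds of constant scalar curvature with such singularities, and with no non-zero holomorphic vector field with zeros, have resolutions of constant scalar curvature. We also exhibit line bundles over $\bC\bP^1\times\bC\bP^1$ on which each K\"ahler class contains two complete scalar-flat metrics with non-isometric cones at infinity.
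\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with complete K\"ahler manifolds whose link at infinity is a toric Sasaki manifold of constant scalar curvature (cscS). The toric Sasaki--Einstein metrics of Futaki, Ono and Wang~\cite{FOW} are known to bound complete Ricci-flat K\"ahler metrics on crepant resolutions of their cones~\cite{vC,Goto,CH}. That theory requires the first Chern class of the contact distribution to vanish and a crepant resolution to exist. Most toric cones meet neither requirement, and the natural equation for them is the vanishing of the scalar curvature.

Let $(N^{2n+1},\bfD)$ be a compact toric contact manifold of Reeb type with $n>1$, and put $m=n+1$. It is determined by its moment cone $\mC\subset\bR^m$, which is strictly convex and good~\cite{Lerman}. The cone $\mC$ also defines an affine toric variety $Y$ of dimension $m$, smooth away from its apex $o$. A compatible toric Sasaki metric on $N$ gives a K\"ahler cone metric $\omega_c$ on $Y\setminus\{o\}$, whose radial distance we denote by $\rho$.

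Toric cscS metrics were studied by Legendre~\cite{Leg}. They come in rays of transversal homothety and their transversal scalar curvature is positive. Each ray therefore contains exactly one metric whose cone is scalar-flat. Legendre showed that such a ray exists when $m=3$ and $\mC$ has four facets, and that there may be several. Further scalar-flat cones are constructed in~\cite{ALP}.

By a \emph{toric resolution} we mean a proper equivariant morphism $\pi\colon X\to Y$ from a smooth toric variety which is an isomorphism over $Y\setminus\{o\}$.

\begin{problem}\label{prob}
Given a scalar-flat toric cone $(Y,\omega_c)$, which K\"ahler classes on which toric resolutions of $Y$ contain a complete scalar-flat K\"ahler metric asymptotic to $\omega_c$?
\end{problem}

In complex dimension $2$ the cone is $\bC^2/\Gamma$, and the toric metrics are given by the explicit construction of Joyce and Calderbank--Singer~\cite{Joyce1,CS}; see also~\cite{LeBrun,ASD}, and~\cite{HV} for existence results without symmetry. This construction has no analogue for $m\geq3$. To our knowledge, the solutions available there, even for flat cones, are of three kinds:
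\begin{itemize}
\item Ricci-flat metrics on crepant resolutions~\cite{Joyce2,vC,Goto,CH};
\item metrics given by an ansatz on special spaces, such as bundles~\cite{Simanca,HS} and non-compact weighted projective spaces~\cite{AR};
\item metrics obtained from these by perturbation or gluing.
\end{itemize}
The closest result is due to Apostolov and Rollin~\cite{AR}. They treat the cyclic quotient singularities that can be resolved by successive weighted blow-ups at isolated points, in K\"ahler classes where each new exceptional divisor is very small.

On compact toric manifolds the corresponding equation is obstructed by stability, even when the Futaki invariant vanishes~\cite{Don02}. Our main result says that there is no such obstruction in Problem~\ref{prob}.

\begin{theorem}\label{main}
Let $(Y,\omega_c)$ be the scalar-flat cone of a ray of toric cscS metrics, with $m=\dim_\bC Y\geq3$, and let $X$ be any toric resolution of $Y$. Then every K\"ahler class of $X$ contains a complete toric scalar-flat K\"ahler metric $\omega$ asymptotic to $\omega_c$. Given $\epsilon>0$, it can be chosen so that
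$$|\nabla^k(\omega-\omega_c)|=O(\rho^{-2+\epsilon-k})\qquad\text{for all }k\geq0 .$$
If the class is compactly supported, the exponent $-2$ can be replaced by $-m$.
\end{theorem}

The hypothesis on the cone is necessary, since a cone to which a scalar-flat metric is asymptotic is itself scalar-flat. The metric is determined by its behaviour at infinity, in the sense of Proposition~\ref{unique}.

Scalar-flat ALE metrics are the local models in the gluing theorem of Arezzo and Pacard~\cite{AP}, where their existence is a hypothesis. Theorem~\ref{main} supplies them for all isolated abelian quotient singularities.

\begin{theorem}\label{ALE}
Let $m\geq3$.
\begin{enumerate}
\item If $\Gamma\subset U(m)$ is a finite abelian group acting freely on $S^{2m-1}$, every K\"ahler class on every toric resolution of $\bC^m/\Gamma$ contains a scalar-flat ALE K\"ahler metric.
\item Let $M$ be a compact K\"ahler orbifold of dimension $m$ and constant scalar curvature, with isolated singularities and abelian local groups. Suppose that no non-zero holomorphic vector field on $M$ has a zero. Then the manifold obtained by choosing any projective toric resolution of each singular point carries a K\"ahler metric of constant scalar curvature.
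\end{enumerate}
\end{theorem}

The non-uniqueness found in~\cite{Leg} also passes from the link to the filling.

\begin{theorem}\label{nonunique}
Let $p>5q$ be coprime positive integers. Every K\"ahler class on the total space of $\mathcal O(-p,-q)\to\bC\bP^1\times\bC\bP^1$ contains two complete scalar-flat K\"ahler metrics whose cones at infinity are not isometric.
\end{theorem}

We solve Abreu's equation on large compact truncations of the moment polyhedron of $X$ and pass to the limit. The first step is an inequality for convex functions, which expresses that $X$ is automatically stable relative to its cone. It bounds an energy independently of the truncation. The second step is an a priori estimate that ignores the exceptional set and so survives the rescaling of $X$ to $Y$. Together they allow us to carry smooth control inwards, one dyadic scale at a time.

The second step rests on the work of Chen and Cheng~\cite{CC}. The integral estimate for the trace in Proposition~\ref{Lq} and the computation in Lemma~\ref{local} are theirs; we give proofs because we need weights and a non-constant scalar curvature. Their method was applied to Abreu's equation on compact polytopes in~\cite{LLS}. Using a background potential with logarithmic poles is a device of Tsuji~\cite{Tsuji}.

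Section~\ref{secreview} reviews symplectic potentials and constructs the truncations and a background metric. The energy is bounded in Section~\ref{secenergy}, and the a priori estimates are in Section~\ref{secest}. Theorem~\ref{main} is proved in Section~\ref{secproof}. Section~\ref{secex} is devoted to examples and contains the proofs of Theorems~\ref{ALE} and~\ref{nonunique}.

\section{Toric metrics on cones and resolutions: A quick review}\label{secreview}

\subsection{Symplectic potentials}
We refer to~\cite{Guillemin,Abreu,Don02,Don05} for this material. Let $T$ be a torus of dimension $m$ with Lie algebra $\kt$. Let
$$P=\{x\in\kt^*\mid L_k(x)\geq0\ \text{for all }k\},\qquad L_k=\langle\nu_k,\cdot\rangle+a_k,$$
be a Delzant polyhedron with primitive normals $\nu_k$. It defines a toric manifold with a class $[P]$ in its second real cohomology. On the open orbit $(\bC^*)^m$ we put $\xi_j=\log|z_j|^2$.

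The set $\mS(P)$ of \emph{symplectic potentials} consists of the functions $u$ such that $u-\sum L_k\log L_k$ is smooth on $P$ and the restriction of $u$ to the interior of each face has positive definite Hessian. (We omit the factor $\frac12$ used in~\cite{Leg}.) The Legendre transform $\varphi(\xi)$ of $u$ is the potential of a toric K\"ahler metric $\omega=\ddb\varphi$ in $[P]$, with moment map $\mu=\nabla\varphi$. When $P$ is unbounded this requires $\nabla u$ to be onto, which will always be the case. Adding an affine function to $u$ moves $\omega$ by an element of $T^\bC$.

The matrix $H=(\Hess u)^{-1}$ is smooth on $P$, and
$$S(u)=-\sum_{j,k}\frac{\del^2H_{jk}}{\del x_j\del x_k}$$
is half the scalar curvature. In holomorphic coordinates, $S(u)\circ\mu=-\Delta_\varphi\log\det(g_{j\bar k})$, where $\Delta_\varphi=g^{j\bar k}\del_j\del_{\bar k}$. On invariant functions, $\Delta_\varphi=\tr\big((\Hess\varphi)^{-1}\Hess\,\cdot\,\big)$ in the variables $\xi$.

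Near a point lying on exactly $l$ facets, take their defining functions as the coordinates $x_1,\dots,x_l$. Then $\varphi$ is a smooth function of $t_k=|z_k|^2$ for $k\leq l$ and of $\xi_j$ for $j>l$. Moreover $x_k=t_k\,\del\varphi/\del t_k$ and
\begin{equation}\label{legendre}
u-\sum_{k\leq l}x_k\log x_k=-\sum_{k\leq l}x_k\log\frac{\del\varphi}{\del t_k}+\sum_{j>l}x_j\xi_j-\varphi .
\end{equation}
So local K\"ahler potentials converge in $C^\infty$ to a strictly plurisubharmonic limit if and only if the left sides of~\eqref{legendre} converge in $C^\infty$ to that of a symplectic potential. We then say that the potentials \emph{converge smoothly}. The constants $a_k$ are allowed to vary along the sequence.

Let $d\sigma$ be the measure on $\del P$ given on each facet by $d\sigma\wedge dL_k=\pm dx$. If $\chi$ is smooth with compact support in $P$, and $f$ is smooth on $P$ or is a potential, integration by parts gives
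\begin{equation}\label{ibp}
\int_P\chi\,\tr(H\Hess f)\,dx=\int_{\del P}\chi f\,d\sigma+\int_Pf\sum_{j,k}\frac{\del^2(\chi H_{jk})}{\del x_j\del x_k}\,dx .
\end{equation}

\begin{definition}
For two potentials $u,u'$ put $B=H'\Hess u$ and $e=\tr(B+B^{-1}-2I)\geq0$. The \emph{energy} of $u$ relative to $u'$ on a set $\Omega$ is $\mE(u,u';\Omega)=\int_\Omega e\,dx$.
\end{definition}

For a matrix $M$ with real eigenvalues, $|M|$ denotes the sum of their absolute values. The eigenvalues of $B$ are positive, and one checks on each of them that
\begin{equation}\label{elem}
\tr B+\tr B^{-1}=e+2m,\qquad |B-I|\leq e+\sqrt{me}.
\end{equation}
If $P$ is compact, \eqref{ibp} with $\chi=1$ and $f=u-u'$ yields
\begin{equation}\label{bregman}
\mE(u,u';P)=\int_P\big(S(u)-S(u')\big)(u-u')\,dx .
\end{equation}

\subsection{Cones and resolutions}
Let $b\in\kt$ be the Reeb vector of $\omega_c$, normalized so that $r=\langle b,\cdot\rangle$ pulls back to $\rho^2/2$ under the moment map $\mu_c$. The function $r$ is positive on $\mC\setminus\{0\}$. By~\cite{MSY}, the cone has K\"ahler potential $\varphi_c=\rho^2/2$ and a symplectic potential $u_c$ with
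$$u_c(\lambda x)=\lambda u_c(x)+\lambda\log\lambda\; r(x).$$
Its dilations are the translations $\xi\mapsto\xi+b\log\lambda$. We assume from now on that $S(u_c)=0$.

A K\"ahler class on a toric resolution $X$ is positive on the compact invariant curves. It is therefore of the form $[P]$ for a Delzant polyhedron $P$ with recession cone $\mC$, see~\cite{CLS}. The unbounded facets of $P$, defined by $L_1,\dots,L_d$, have the same normals as the facets of $\mC$. The other normals are positive on $\mC\setminus\{0\}$. The class is compactly supported if and only if $P$ can be translated so that $a_1=\dots=a_d=0$. We fix $P$ for the rest of the paper.

The \emph{rescaling} of a potential $u$ by $\lambda>0$ is
$$u^\lambda(x)=\lambda^{-1}u(\lambda x)-r(x)\log\lambda .$$
It is a potential on the polyhedron dilated by $\lambda^{-1}$. We have $S(u^\lambda)(x)=\lambda S(u)(\lambda x)$, and energies are multiplied by $\lambda^{-m}$. We call $u\in\mS(P)$ \emph{asymptotic to the cone} if $u^\lambda\to u_c$ smoothly on compact subsets of $\mC\setminus\{0\}$ as $\lambda\to\infty$.

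\subsection{Truncations}
Cut $\mC$ by a distant rational hyperplane. The singular faces thus created lie in this hyperplane, and we resolve them by further small cuts. We obtain a polytope
$$Q=\mC\cap\{M_j\geq0\ \text{for all }j\}$$
which is Delzant away from the apex. The affine functions $M_j$ have primitive linear parts, and there is $t_0>0$ with $M_j>t_0$ on $\mC\cap\{r\leq8\}$. Let $\bar Y\supset Y$ be the toric variety of $Q$.

For all large $s$ the polytope
$$P_s=\{x\in P\mid M_j(x/s)\geq0\ \text{for all }j\}$$
is Delzant, and its normal fan does not depend on $s$. It defines a compact toric manifold $\bar X\supset X$ which resolves $\bar Y$. Moreover $s^{-1}P_s\to Q$ as $s\to\infty$.

\subsection{A background metric}

\begin{lemma}\label{background}
For every $\gamma\in(0,1)$ there is $u_0\in\mS(P)$, asymptotic to the cone, such that $S(u_0)$ has compact support and the corresponding metric satisfies
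$$|\nabla^k(\omega_0-\omega_c)|=O(\rho^{-2+2\gamma-k})\qquad\text{for all }k\geq0.$$
If $[P]$ is compactly supported, we can take $\omega_0=\omega_c$ outside a compact set.
\end{lemma}

\begin{proof}
On the open orbit put
$$\Theta=-\sum_{k\leq d}a_k\log\frac{\langle\nu_k,\mu_c\rangle}{\varphi_c}.$$
This function is invariant under dilations. Along the toric divisors of $Y\setminus\{o\}$ it has the same logarithmic singularities as a K\"ahler potential of class $[P]$. Hence $\theta=\ddb\Theta$ extends smoothly to $Y\setminus\{o\}$, and $|\nabla^k\theta|=O(\rho^{-2-k})$.

Let $C^{k,\alpha}_\gamma$ be the weighted H\"older space of functions of size $\varphi_c^\gamma$ on $Y\setminus\{o\}$. Let $-\mathbb L$ be the linearization of the scalar curvature at $\omega_c$. It is elliptic and homogeneous under dilations. For $\gamma$ outside a discrete set, $\mathbb L\colon C^{4,\alpha}_\gamma\to C^{0,\alpha}_{\gamma-2}$ is therefore an isomorphism~\cite{MP,LM}. We decrease $\gamma$ if necessary to avoid this set.

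Let $\chi_R$ be a function of $\varphi_c/R$ which vanishes for $\varphi_c\leq R$ and equals $1$ for $\varphi_c\geq2R$. Consider the map
$$f\longmapsto\mathbb L^{-1}\Big(\chi_R\big(S(\omega_c+\theta+\ddb f)+\mathbb Lf\big)\Big)$$
on the unit ball of $T$--invariant functions in $C^{4,\alpha}_\gamma$. It sends $0$ to an element of norm $O(R^{-\gamma})$, and its Lipschitz constant is $O(R^{\gamma-1})$. For large $R$ it has a fixed point $f$. The form $\omega_c+\theta+\ddb f$ is then K\"ahler and scalar-flat on $\{\varphi_c\geq2R\}$. Schauder estimates on annuli bound the higher derivatives of $f$. If $a_1=\dots=a_d=0$, then $\Theta=f=0$.

Let $\bar\varphi$ be a toric K\"ahler potential on $\bar X$ in one of the classes $[P_s]$. The function $\bar\varphi-\Theta$ is smooth on $Y\setminus\{o\}$. Since $\nabla\bar\varphi$ is bounded, it grows at most logarithmically under dilations. For a large constant $K$, a regularized maximum of $\bar\varphi+K$ and $\varphi_c+\Theta+f$ equals the first function near $\{\varphi_c=2R\}$ and the second near infinity. Extend it inwards by $\bar\varphi+K$. This is a K\"ahler potential $\varphi_0$ on $X$ with proper moment map and image $P$. Its Legendre transform $u_0$ has the required properties.
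\end{proof}

\noindent\textbf{Convention:} From now on $u_0\in\mS(P)$ is any potential that is asymptotic to the cone and such that $S_0=S(u_0)$ has compact support. We write $H_0=(\Hess u_0)^{-1}$.

\medskip
Choose a convex function $\kappa$ on $[0,\infty)$ such that $\kappa(t)-t\log t$ is smooth and $\kappa=0$ for $t\geq t_0$. For large $s$,
$$\bar u_s(x)=u_0(x)+s\sum_j\kappa\big(M_j(x/s)\big)$$
belongs to $\mS(P_s)$ and equals $u_0$ on $\{r\leq8s\}$. The rescalings $\bar u_s^{\,s}$ converge smoothly on compact subsets of $Q\setminus\{0\}$.

\section{The energy of the truncated problem}\label{secenergy}

\noindent\textbf{Notation:} Put $\Omega_s=P\cap\{r\leq s\}$ and $A_s=P\cap\{s\leq r\leq4s\}$. Fix $r_1$ large, so that $S_0$ is supported in $\Omega_{r_1}$ and $r\geq-r_1$ on $P$. The letter $\ell$ always denotes an affine function.

\medskip
Since $u_0$ is asymptotic to the cone, we may assume the following for all $s\geq r_1$. The convex bodies $s^{-1}A_s$ are uniformly bi-Lipschitz to a ball. On $A_s$, the matrices $s^{-1}H_0$ and $\del H_0$ are uniformly bounded, and $H_0\geq C^{-1}\dist(\cdot,\del P)\,I$.

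The weighted Poincar\'e inequality~\cite{BS} states that, on a bounded Lipschitz domain, $\inf_{c\in\bR}\|h-c\|_{L^p}\leq C\|\dist(\cdot,\del)\,\nabla h\|_{L^p}$ for $1\leq p<\infty$. Applying it to the first derivatives of $f$, we find for $p=1,2$ an affine function $\ell$ with
\begin{equation}\label{poincare}
s^{-1}\|f-\ell\|_{L^p(A_s)}+\|\nabla(f-\ell)\|_{L^p(A_s)}\leq C\,\big\|\,|H_0\Hess f|\,\big\|_{L^p(A_s)} .
\end{equation}

By~\eqref{ibp}, the integral of $S(u)$ against an affine function is the same for all $u\in\mS(P_s)$. So we cannot simply remove $S_0$ from the scalar curvature of $\bar u_s$; we move its moments to the scale $s$ instead. Let $\beta_0,\dots,\beta_m$ be smooth functions, supported in the interior of $\mC\cap\{5<r<6\}$, that are $L^2$--dual to $1,x_1,\dots,x_m$. Put
$$R_s(x)=s^{-m}\Big(\beta_0(x/s)\int_PS_0\,dx+s^{-1}\sum_{j\geq1}\beta_j(x/s)\int_Px_jS_0\,dx\Big).$$
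Then $|R_s|\leq Cs^{-m}$, and $R_s-S_0$ is orthogonal to the affine functions. We shall solve
\begin{equation}\label{path}
S(u)=S(\bar u_s)+t\,(R_s-S_0),\qquad u\in\mS(P_s),\quad t\in[0,1].
\end{equation}
A solution for $t=1$ is scalar-flat on $\Omega_{5s}$.

The next lemma is the reason why no stability hypothesis appears in Theorem~\ref{main}.

\begin{lemma}\label{stability}
There is $c\in(0,1)$ such that, for all large $s$ and every function $f$ on $\Omega_{8s}$ that is the restriction of a symplectic potential,
$$\int(R_s-S_0)f\,dx\leq(1-c)\int_{\Omega_{8s}}\tr(H_0\Hess f)\,dx .$$
\end{lemma}

\begin{proof}
Call $J$ the integral on the left and $I$ the one on the right. Neither changes when an affine function is added to $f$. Let $\lambda$ range over the numbers $2s,s,s/2,\dots$ that are at least $r_1$, and let $\mathcal N$ be how many there are. Put
$$I_\lambda=\int_{A_\lambda}\tr(H_0\Hess f)\,dx,\qquad \delta_\lambda=\sum_{\lambda'\geq\lambda}(\lambda/\lambda')^{m-1}I_{\lambda'} .$$
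Since $f$ is convex, \eqref{poincare} gives affine functions $\ell_\lambda$ with $\|f-\ell_\lambda\|_{L^1(A_\lambda)}\leq C\lambda I_\lambda$. Comparing them on $A_\lambda\cap A_{2\lambda}$ shows that
$$|\ell_\lambda-\ell_{2\lambda}|\leq C\lambda^{1-m}(I_\lambda+I_{2\lambda})\quad\text{on }\Omega_{4\lambda}.$$
We subtract $\ell_{2s}$ from $f$ and sum these inequalities. This gives
\begin{equation}\label{annuli}
\|f\|_{L^1(A_\lambda)}\leq C\lambda\,\delta_\lambda,\qquad \Big|\int R_sf\,dx\Big|\leq Cs^{1-m}I .
\end{equation}
As $\sum\delta_\lambda\leq CI$, we can fix $\lambda$ such that $\delta:=\delta_\lambda\leq CI/\mathcal N$.

Let $x\in\Omega_{2\lambda}$ and let $y\in P\cap\{3\lambda\leq r\leq4\lambda\}$. Then $\frac12(x+y)\in A_\lambda$, and $f(x)\geq2f(\frac12(x+y))-f(y)$. Averaging over $y$ and using~\eqref{annuli}, we see that
$$\tilde f:=f+C\lambda^{1-m}\delta\geq0\quad\text{on }\Omega_{2\lambda}.$$

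Next take a cut-off $\chi$, a function of $r/\lambda$, which equals $1$ on $\Omega_\lambda$ and vanishes outside $\Omega_{2\lambda}$. The coefficient of $f$ in the last integral of~\eqref{ibp} is $-S_0$, plus a term of size $O(\lambda^{-1})$ supported in $A_\lambda$. The set $\del P\cap\Omega_{2\lambda}$ has measure $O(\lambda^{m-1})$. Hence
\begin{equation}\label{boundary}
\int_{\del P}\chi\tilde f\,d\sigma\leq I+\int S_0f\,dx+C\delta\leq I-J+C\big(\delta+s^{1-m}I\big).
\end{equation}

Finally, foliate $\Omega_{r_1}$ by parallel chords on which $r$ is constant. They have bounded length, and both of their ends lie on $\del P$. On each chord the non-negative convex function $\tilde f$ is at most the sum of its values at the ends. Therefore
$$\int_{\Omega_{r_1}}\tilde f\,dx\leq C\int_{\del P}\chi\tilde f\,d\sigma .$$
This bounds $|\int S_0f\,dx|$. With~\eqref{annuli} and~\eqref{boundary} we obtain
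$$J\leq C_1(I-J)+C_2\big(\mathcal N^{-1}+s^{1-m}\big)I,$$
where $C_1,C_2>0$ depend neither on $s$ nor on $f$. For large $s$ the last term is at most $I/2$. The lemma follows with $c=1/(2+2C_1)$.
\end{proof}

\begin{proposition}\label{energy}
There are $s_1$ and $C$ such that every solution $u$ of~\eqref{path}, with $t\in[0,1]$ and $s=2^js_1$ for some integer $j\geq0$, satisfies $\mE(u,\bar u_s;P_s)\leq C$.
\end{proposition}

\begin{proof}
Write $w=u-\bar u_s$ and $\mE=\mE(u,\bar u_s;P_s)$. By~\eqref{bregman},
$$\mE=t\int(R_{s_1}-S_0)w\,dx+t\sum_\lambda\int(R_{2\lambda}-R_\lambda)w\,dx ,$$
where $\lambda$ ranges over $s_1,2s_1,\dots,s/2$. We apply Lemma~\ref{stability} to $f=u$ and use~\eqref{elem}. This bounds the first integral by
$$(1-c)\int_{\Omega_{8s_1}}\tr B\,dx+C(s_1)\leq(1-c)\,\mE+C(s_1).$$
The function $R_{2\lambda}-R_\lambda$ is supported in $A_{4\lambda}$ and is orthogonal to the affine functions. By~\eqref{poincare} and~\eqref{elem},
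$$\Big|\int(R_{2\lambda}-R_\lambda)w\,dx\Big|\leq C\lambda^{1-m}\int_{A_{4\lambda}}|B-I|\,dx\leq C\lambda^{1-m}\mE+C\lambda^{1-m/2}\sqrt\mE .$$
Both terms are summable in $\lambda$, because $m\geq3$. Thus
$$\mE\leq(1-c+Cs_1^{1-m})\,\mE+C\sqrt\mE+C(s_1).$$
It remains to fix $s_1$ with $Cs_1^{1-m}\leq c/2$.
\end{proof}

\section{Estimates away from the exceptional set}\label{secest}

In this section $\Pi_i=\lambda_i^{-1}P_{\lambda_i}$, and we treat two cases together:
\begin{itemize}
\item[(a)] the sequence $\lambda_i$ is constant; we put $\Pi_\infty=\Pi_i$ and $U=\bar X$;
\item[(b)] $\lambda_i\to\infty$; we put $\Pi_\infty=Q$ and $U=\bar X\setminus\pi^{-1}(o)=\bar Y\setminus\{o\}$.
\end{itemize}
We consider potentials $u_i\in\mS(\Pi_i)$ such that, for every compact set $K$ in the interior of $\Pi_\infty$ and all large $i$,
\begin{equation}\label{hyp}
\sup_{\Pi_i}|S(u_i)|\leq C,\qquad \sup_K|u_i|+\int_K\tr H_i\,dx\leq C_K .
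\end{equation}

\subsection{Integral estimates}
We first choose comparison metrics. In case (a) we put $Z=\bar X$ and $\Pi_i'=\Pi_i$.

In case (b), let $Y'\to\bar Y$ be the star subdivision along a rational ray in the interior of the dual cone of $\mC$. Let $Z$ be a projective toric resolution of the common refinement of the fans of $Y'$ and $\bar X$, which leaves the smooth cones untouched. Then $Z$ contains $U$, and $Z\setminus U$ is a union of toric divisors $D_k$. The variety $Y'$ is $\bQ$--factorial and its exceptional divisor is anti-ample over $\bar Y$. So there are small numbers $d_k>0$ such that $[Q]-\sum d_k[D_k]$ is a K\"ahler class on $Z$. By openness, $[\Pi_i]-\sum d_k[D_k]$ is K\"ahler for large $i$. We denote its polytope by $\Pi_i'\subset\Pi_i$.

In both cases, let $u_i'$ be the Guillemin potential $\sum L\log L$ of $\Pi_i'$, with K\"ahler potential $\varphi_i'$. The metrics $\omega_i'$ converge smoothly on $Z$, so their curvature is uniformly bounded. We drop the index $i$ and define, on $U$,
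$$\psi=\varphi-\varphi',\qquad F=\log\frac{\omega^m}{\omega'^m},\qquad \tau=\tr_{\omega'}\omega,\qquad \tau^*=\tr_\omega\omega' .$$

\begin{proposition}\label{Lq}
Assume~\eqref{hyp}. On every compact subset of $U$, the functions $|\psi|$ and $-F$ are bounded from above, and $\tau$ is bounded in $L^q(\omega'^m)$ for every finite $q$, uniformly in $i$.
\end{proposition}

\begin{proof}
Let $\delta_k$ be the squared norm of a defining section of $D_k$. The form $\omega$ is smooth on $Z$, hence so is $\tau$. Up to smooth functions on $Z$,
\begin{equation}\label{poles}
\psi=-\sum d_k\log\delta_k,\qquad F=\sum e_k\log\delta_k,
\end{equation}
where the $e_k\geq0$ are the discrepancies of $Z\to\bar X$. We also have
\begin{equation}\label{laplacians}
\Delta_\varphi\psi=m-\tau^*,\qquad \Delta_\varphi F=-S+\tr_\omega\Ric(\omega').
\end{equation}
Fix a constant $A$ that is large compared with the curvature of $\omega'$ and with the numbers $(e_k+2)/d_k$. It can be taken independent of $i$.

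By convexity and~\eqref{hyp}, $u\geq-C$ on $\Pi$. So $\psi$ is at most a constant plus the difference of the support functions of $\Pi$ and $\Pi'$. This difference does not depend on $i$, and is bounded on compact subsets of $U$. Thus $\psi$ is locally bounded from above.

\smallskip
\emph{Step 1. For each $\eta\in(0,1)$ we have, on the open orbit,}
\begin{equation}\label{upperF}
F\leq A\psi+C_\eta+C\eta|\xi| .
\end{equation}
Fix a closed ball $K$ that lies in the interior of all the $\Pi_i'$ and of their limit. For $p\in K$, the function $\langle p,\xi\rangle-\varphi'(\xi)$ is uniformly bounded from above. It is at least $-C(1+|\xi|)$, and it tends to $-\infty$ as $|\xi|\to\infty$. Put $G=F-A\psi-\eta\varphi'$. By~\eqref{poles}, $F-A\psi$ is bounded from above for each $i$. So $G+\eta\langle p,\xi\rangle$ attains its maximum on $\bR^m$.

Let $\Gamma$ be the set of all these maximum points as $p$ ranges over $K$. Then $\nabla G(\Gamma)\supset-\eta K$, and $\Hess G\leq0$ on $\Gamma$. By~\eqref{laplacians}, $\Delta_\varphi G\geq-C$. The arithmetic--geometric mean inequality gives $\det(-\Hess G)\leq C\det\Hess\varphi$ on $\Gamma$. By the area formula,
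\begin{equation}\label{area}
\eta^m|K|\leq C\int_\Gamma\det\Hess\varphi\,d\xi=C\,|\mu(\Gamma)| .
\end{equation}

Suppose that all the maxima exceed a number $t$. Then $F-A\psi>t-C$ on $\Gamma$. Now regard $F-A\psi$ as a function of $x\in\Pi$. On a compact subset of the interior of $\Pi_\infty$, both $\xi$ and $\psi$ are bounded, $F=\log\det H+O(1)$, and $\tr H$ is bounded in $L^1$. Such a subset can be chosen with complement of arbitrarily small measure in $\Pi$. Hence $|\mu(\Gamma)|\to0$ as $t\to\infty$, uniformly in $i$. This contradicts~\eqref{area} when $t$ is large in terms of $\eta$. So one of the maxima is at most $C_\eta$, which is~\eqref{upperF}.

\smallskip
\emph{Step 2. We have $\psi\geq-C$ and $F\geq-A\psi-C$ on $U$.}
Let $x$ be an interior point of $\Pi'$ with $u(x)>u'(x)$, and put $\xi=\nabla u(x)$. Then
$$\varphi(\xi)=\langle x,\xi\rangle-u(x)<\langle x,\xi\rangle-u'(x)\leq\varphi'(\xi),$$
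that is, $\psi(\xi)<0$. The density $\det\Hess\varphi'$ decays exponentially in $|\xi|$, uniformly in $i$. So~\eqref{upperF}, with $\eta$ small, gives
$$\int_{\Pi'\cap\{u>u'\}}|\nabla u|^{2m}dx\leq\int_{\{\psi<0\}}|\xi|^{2m}e^F\det\Hess\varphi'\,d\xi\leq C .$$
The gradient of $u'$ is also bounded in $L^{2m}$, and $u-u'$ is bounded on $K$. Morrey's inequality, applied to $(u-u')_+$, yields $u\leq u'+C$ on $\Pi'$. Taking Legendre transforms, we get $\psi\geq-C$.

By~\eqref{poles}, the function $-F-A\psi$ attains its maximum in $U$. By~\eqref{laplacians}, its Laplacian is at least $\tau^*-C$. At the maximum we thus have $me^{-F/m}\leq\tau^*\leq C$. Since $\psi\geq-C$, the second inequality follows.

\smallskip
\emph{Step 3. The trace.}
Let $p\geq2$ be an integer. Put
$$v=e^{-(p+1)(F+A\psi)}\tau,\qquad W=F+A'\psi,\qquad A'=\tfrac{p+1}{p}A .$$
Then $ve^F=e^{-pW}\tau$. Let $\Delta'$ be the Laplacian of $\omega'$. The Aubin--Yau inequality reads $\Delta_\varphi\log\tau\geq\tau^{-1}\Delta'F-C\tau^*$. We combine it with~\eqref{laplacians} and with $\Delta'F\geq\Delta'W-A'\tau$ to get
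\begin{equation}\label{logv}
\Delta_\varphi\log v\geq\tau^{-1}\Delta'W+\tau^*-C_p .
\end{equation}

Multiply~\eqref{logv} by $v^{p+1}\omega^m$ and integrate. By~\eqref{poles} and the choice of $A$, the functions $v$ and $e^{-pW}$ vanish to high order along the $D_k$. Integration by parts therefore produces no boundary terms. The left side becomes $-(p+1)\int v^{p-1}|\del v|^2_\omega\,\omega^m$. The first term on the right becomes
\begin{align*}
\int v^pe^{-pW}\Delta'W\,\omega'^m
&=p\int e^{-pW}\Big(v^p|\del W|^2_{\omega'}-v^{p-1}\mathrm{Re}\langle\del v,\del W\rangle_{\omega'}\Big)\omega'^m\\
&\geq-\frac p4\int e^{-pW}v^{p-2}|\del v|_{\omega'}^2\,\omega'^m\ \geq\ -\frac p4\int v^{p-1}|\del v|_\omega^2\,\omega^m .
\end{align*}
In the last step we used $|\del v|^2_{\omega'}\leq\tau|\del v|^2_\omega$. It follows that
$$\int v^{p+1}(\tau^*-C_p)\,\omega^m\leq0 .$$

On the set where $\tau^*\leq C_p+1$ we have $\tau\leq(\tau^*)^{m-1}e^F\leq Ce^F$. There $v\leq Ce^{-pF-(p+1)A\psi}$, which is bounded by Step 2. Hence $\int v^{p+1}\omega^m$ is bounded.

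On a compact subset of $U$, the function $\psi$ is bounded and $F$ is bounded from below. So $v$ is bounded in $L^{p+1}(\omega'^m)$ there. The same is true of $e^{(p+1)F}$, by~\eqref{upperF} with $\eta$ small in terms of $p$. Therefore $\tau$ is bounded in $L^{(p+1)/2}$, and $p$ is arbitrary.
\end{proof}

\subsection{Pointwise estimates}

\begin{lemma}\label{local}
Let $\varphi$ be smooth and strictly plurisubharmonic on the ball of radius $2$ in $\bC^m$. Put $g=(\varphi_{j\bar k})$, $F=\log\det g$, $\tau=\tr g$ and $S=-\Delta_\varphi F$. Suppose that
$$|S|\leq C_0,\qquad |\del S|^2_g\leq C_0\tau,\qquad F\geq-C_0,\qquad \|\tau\|_{L^{4m(m+1)}}\leq C_0 .$$
Then $\tau+|\del F|_g^2\leq C(C_0,m)$ on the ball of radius $1/2$.
\end{lemma}

\begin{proof}
The Ricci form of $g$ is $-\ddb F$. The Bochner formula then gives, with covariant derivatives and norms taken with respect to $g$,
$$e^{-F/2}\Delta_\varphi\big(e^{F/2}|\del F|^2\big)=\big|F_{jk}+\tfrac12F_jF_k\big|^2+|F_{j\bar k}|^2-\tfrac12S|\del F|^2-2\,\mathrm{Re}\langle\del S,\del F\rangle .$$
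Differentiating $F=\log\det g$ twice shows that $\Delta_\varphi\tau\geq-\tau|F_{j\bar k}|$. So the function $V=1+\tau+e^{F/2}|\del F|^2$ satisfies
$$\Delta_\varphi V\geq-C(1+\tau)^mV .$$
Note also that $\tr g^{-1}\leq C\tau^{m-1}$.

Let $\chi$ be a cut-off equal to $1$ on the unit ball. We integrate $\Delta_\varphi F=-S$ against $\chi^2e^{-F/2}(\ddb\varphi)^m$ and obtain, with respect to Lebesgue measure,
$$\int\chi^2e^{F/2}|\del F|^2\leq C\int e^{F/2}(1+\tr g^{-1})\leq C .$$
Thus $V$ is bounded in $L^1$ on the unit ball.

We conclude as in~\cite[Theorem 9.20]{GT}. Put $\zeta=1-|z|^2$ and $\tilde V=\zeta^{8m}V$ on the unit ball. On the upper contact set of $\tilde V$, its Euclidean gradient is at most $C\tilde V/\zeta$. Hence $\Delta_\varphi\tilde V\geq-C(1+\tau)^m\zeta^{-2}\tilde V$ on that set. Since $(\det g)^{1/m}\leq\tau$, the Alexandrov maximum principle gives
\begin{align*}
\sup\tilde V&\leq C\big\|(1+\tau)^{m+1}\zeta^{-2}\tilde V\big\|_{L^{2m}}\\
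&\leq C(\sup\tilde V)^{1-\frac1{4m}}\,\big\|(1+\tau)^{m+1}\big\|_{L^{4m}}\,\|V\|_{L^1}^{\frac1{4m}} .
\end{align*}
So $\tilde V$ is bounded.
\end{proof}

\begin{corollary}\label{compactness}
Assume~\eqref{hyp}. Along a subsequence, the moment maps $\mu_i$ converge locally uniformly on $U$ to a map $\mu_\infty$. Let $z\in U$, and suppose that all derivatives of the functions $S(u_i)$ are uniformly bounded on a fixed neighbourhood of $\mu_\infty(z)$. Then the potentials converge smoothly near $z$ and near $\mu_\infty(z)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{Lq}, the $\psi_i$ are bounded in $W^{2,q}_{\rm loc}(U)$ for all $q$. A subsequence converges in $C^1_{\rm loc}$, and then so do the $\mu_i$ in $C^0_{\rm loc}$.

Near $z$, the scalar curvature is a uniformly smooth function of $\mu_i$. The differential of a component of $\mu_i$ has the same norm as the corresponding Killing field, so $|\del\mu_i|_g^2\leq C\tau$. Hence Lemma~\ref{local} applies in a coordinate ball around $z$. It shows that the metrics are uniformly equivalent to the Euclidean one and that their volume forms are uniformly Lipschitz.

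A bounded plurisubharmonic function with bounded Laplacian, whose Monge--Amp\`ere density is H\"older and bounded away from zero, satisfies an interior $C^{2,\alpha}$ estimate~\cite{Wang}. We then apply Schauder estimates alternately to $\Delta_\varphi F=-S\circ\mu$ and to $\log\det g=F$. This bounds all derivatives, and~\eqref{legendre} transfers the convergence to the symplectic potentials.
\end{proof}

\begin{rem}\label{energyhyp}
Suppose that the energy of $u_i$ relative to $\bar u_{\lambda_i}^{\,\lambda_i}$ is bounded. By~\eqref{elem}, $\Hess u_i$ and $H_i$ are bounded in $L^1$ on compact subsets of the interior of $\Pi_\infty$. Since $u_i$ is convex, the second condition in~\eqref{hyp} then holds after subtracting suitable affine functions.
\end{rem}

\section{The limit of the truncated solutions}\label{secproof}

In this section the scales $s$ and $\lambda$ are of the form $2^js_1$, with $s_1$ as in Proposition~\ref{energy}.

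\subsection{Solving the truncated problem}

\begin{proposition}\label{compactsol}
For each $s$, equation~\eqref{path} has a solution $u_s$ at $t=1$.
\end{proposition}

\begin{proof}
The potential $\bar u_s$ is a solution for $t=0$. Write $S_t$ for the right side of~\eqref{path}. At a solution, the linearization of $\varphi\mapsto S(\varphi)-S_t\circ\mu$ on invariant potentials is minus the Lichnerowicz operator. Its kernel and cokernel consist of the affine functions of $\mu$. By the implicit function theorem we can solve $S(u)=S_{t'}+\ell$ for $t'$ near $t$, with $\ell$ affine. The functions $S(u)$ and $S_{t'}$ have the same integrals against affine functions, so $\ell=0$.

The set of solvable $t$ is thus open. It is closed by Proposition~\ref{energy}, Remark~\ref{energyhyp} and case (a) of Corollary~\ref{compactness}.
\end{proof}

\subsection{From one scale to the next}
For a constant $C_*\geq1$, let $\mA(\lambda)$ be the set of $u\in\mS(P_\lambda)$ such that
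\begin{gather*}
S(u)=0\ \text{ on }\Omega_{3\lambda},\qquad \lambda|S(u)|\leq C_*\ \text{ on }P_\lambda,\\
\mE(u,u_0;\Omega_{3\lambda})\leq C_*,\qquad \mE(u,\bar u_\lambda;P_\lambda)\leq C_*\lambda^m .
\end{gather*}
We fix $C_*$ so large that $u_s\in\mA(s)$ for all $s$, and $\lambda|S(\bar u_\lambda)|\leq C_*-1$ outside $\Omega_{3\lambda}$ for all $\lambda$. This is possible by Proposition~\ref{energy} and the convergence of the rescalings $\bar u_\lambda^{\,\lambda}$.

\begin{lemma}\label{flat}
For every $k$,
$$\lim_{\lambda\to\infty}\ \sup_{u\in\mA(\lambda)}\ \inf_\ell\ \big\|u^\lambda-u_0^\lambda-\ell\big\|_{C^k(\lambda^{-1}A_{\lambda/2})}=0 .$$
\end{lemma}

\begin{proof}
Take $\lambda_i\to\infty$, and let $u_i$ be the rescaling by $\lambda_i$ of an element of $\mA(\lambda_i)$. It is enough to prove the convergence along a subsequence.

The total energy of $u_i$ is bounded, and its energy on $\{r\leq3\}$ tends to $0$. By~\eqref{elem}, the Hessian of $u_i-u_0^{\lambda_i}$ tends to $0$ in $L^1_{\rm loc}$ on the interior of $\mC\cap\{r<3\}$. After subtracting affine functions, the convex functions $u_i$ therefore converge locally uniformly to $u_c$ on this open set. They also satisfy~\eqref{hyp}.

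We apply case (b) of Corollary~\ref{compactness}. By convexity, the gradients of the Legendre transforms converge to $\mu_c$ on the part of the open orbit where $\varphi_c<3$. By continuity, $\mu_\infty=\mu_c$ on all of $\{0<\varphi_c<3\}\subset U$. As $S(u_i)=0$ on $\{r\leq3\}$, the potentials $u_i$ converge smoothly to $u_c$ on compact subsets of $\mC\cap\{0<r<3\}$. The same is true of the $u_0^{\lambda_i}$.
\end{proof}

\begin{lemma}\label{descent}
There is $\lambda_0$ with the following property. If $\lambda_0\leq\lambda\leq s$, then $u_s$ agrees on $\Omega_{3\lambda}$, up to an affine function, with an element of $\mA(\lambda)$.
\end{lemma}

\begin{proof}
This holds for $\lambda=s$, and we argue by descending induction. Let $u\in\mA(2\lambda)$. By Lemma~\ref{flat} there is $\ell$ such that $x\mapsto\lambda^{-1}(u-u_0-\ell)(\lambda x)$ has small $C^4$ norm on $\{2\leq r\leq4\}$. This norm tends to $0$ as $\lambda\to\infty$, uniformly in $u$.

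Let $\chi$ be a fixed function equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$. Put
$$\tilde u=\bar u_\lambda+\chi(r/\lambda)\,(u-u_0-\ell).$$
On $\Omega_{3\lambda}$ this is $u-\ell$. Elsewhere its rescaling is $C^4$--close to that of $\bar u_\lambda$. So if $\lambda$ exceeds some $\lambda_0$, independent of $u$, then $\tilde u$ is a potential on $P_\lambda$ and satisfies the four conditions that define $\mA(\lambda)$.
\end{proof}

\begin{theorem}\label{filling}
Let $u_0\in\mS(P)$ be asymptotic to the cone and scalar-flat outside a compact set. Then there is $u\in\mS(P)$, asymptotic to the cone, with $S(u)=0$ and $\mE(u,u_0;P)<\infty$. For all $\epsilon>0$ and $k\geq0$, the K\"ahler potentials satisfy
$$|\nabla^k(\varphi-\varphi_0)|=O(\rho^{2-m+\epsilon-k}).$$
\end{theorem}

\begin{proof}
Fix $\lambda\geq\lambda_0$ and let $s\to\infty$. Apply case (a) of Corollary~\ref{compactness} to the elements of $\mA(\lambda)$ given by Lemma~\ref{descent}. Since $\bar X$ is compact, every point of $\Omega_{2\lambda}$ is in the image of the limiting moment map. So, modulo affine functions, a subsequence of the $u_s$ converges smoothly on $\Omega_{2\lambda}$.

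A diagonal argument gives $u\in\mS(P)$ with $S(u)=0$. Its energy is finite by Proposition~\ref{energy}. It also inherits the conclusion of Lemma~\ref{flat}.

Put $w=u-u_0$. By~\eqref{poincare} and~\eqref{elem}, there are affine functions $\ell_\lambda$ such that
$$w_\lambda(x)=\lambda^{-1}(w-\ell_\lambda)(\lambda x)$$
has $L^1$ norm $O(\lambda^{-m/2})$ on $\lambda^{-1}A_{\lambda/2}$. By Lemma~\ref{flat}, the $w_\lambda$ are bounded in every $C^k$ there as $\lambda\to\infty$. Interpolation gives
$$\|w_\lambda\|_{C^k}=O(\lambda^{-m/2+\epsilon})\qquad\text{for all }k\text{ and }\epsilon>0.$$
Consecutive annuli overlap. So the constant term of $\ell_{2\lambda}-\ell_\lambda$ is $O(\lambda^{1-m/2+\epsilon})$, and its linear part is $O(\lambda^{-m/2+\epsilon})$. Since $m\geq3$, the $\ell_\lambda$ converge to an affine function, which we subtract from $u$. Then
$$|\del^kw|=O(r^{1-m/2+\epsilon-k})\qquad\text{for all }k\geq0.$$

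In particular each $u_0+tw$, $t\in[0,1]$, is asymptotic to the cone, uniformly in $t$. Its moment map $\mu_t$ is therefore uniformly smooth on rescaled annuli. The estimate for the K\"ahler potentials follows from the formula $\varphi-\varphi_0=-\int_0^1w\circ\mu_t\,dt$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write the K\"ahler class as $[P]$ and apply Theorem~\ref{filling} to the potential $u_0$ of Lemma~\ref{background}. The metric $\omega=\omega_0+\ddb(\varphi-\varphi_0)$ is toric and scalar-flat, and lies in $[P]$. It has the stated decay, and so it is complete.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
Let $u,u'\in\mS(P)$ be scalar-flat and asymptotic to the cone. If $\mE(u,u';P)<\infty$, then $u-u'$ is affine. In particular the metric of Theorem~\ref{filling} is unique up to the action of $T^\bC$.
\end{proposition}

\begin{proof}
Put $w=u-u'$. Let $\chi$ be a cut-off, a function of $r/s$, which equals $1$ on $\Omega_s$ and vanishes outside $\Omega_{2s}$. By~\eqref{ibp}, for every $\ell$,
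$$\int_P\tr\big((H'-H)\Hess(\chi(w-\ell))\big)\,dx=0 .$$
The term in which both derivatives fall on $w$ is $\int\chi e\,dx$.

On $A_s$ the matrices $H$, $H'$ and $H_0$ are uniformly equivalent. So the entries of $H'-H$ are $O(s|B-I|)$, and $|B-I|^2\leq Ce$. Choosing $\ell$ as in~\eqref{poincare} with $p=2$, we bound the remaining terms by $C\int_{A_s}|B-I|^2dx$. Hence
$$\mE(u,u';\Omega_s)\leq C\,\mE(u,u';A_s).$$
The right side tends to $0$ as $s\to\infty$, so $B=I$.
\end{proof}

\section{Examples: Quotient singularities and cones over polygons}\label{secex}

\begin{proof}[Proof of Theorem~\ref{ALE}]
An abelian group $\Gamma$ can be diagonalized, so $\bC^m/\Gamma$ with its flat metric is a scalar-flat toric cone. Its moment cone is good because $\Gamma$ acts freely on the sphere. Since $H^2(S^{2m-1}/\Gamma,\bR)=0$, every K\"ahler class on a resolution is compactly supported. Lemma~\ref{background} and Theorem~\ref{filling} give a scalar-flat metric which equals $\ddb(\rho^2/2+f)$ at infinity, with $|\nabla^kf|=O(\rho^{2-m+\epsilon-k})$. This proves (1).

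The theorem of Arezzo and Pacard~\cite{AP} concerns a compact K\"ahler orbifold of constant scalar curvature with isolated singularities and no non-zero holomorphic vector field with zeros. It states that if each singular point is replaced by a resolution carrying a scalar-flat ALE K\"ahler metric, whose potential has the form above, then the resulting manifold has K\"ahler metrics of constant scalar curvature. A projective toric resolution has a K\"ahler class, so (2) follows from (1).
\end{proof}

Other scalar-flat cones come from the existence theory on the link. In the next statement we use the transversal Futaki invariant $\mathcal F_b$ and the characteristic labeled polytope $(\Delta_b,u_b)$ of a Reeb vector $b$, as defined in~\cite{Leg}.

\begin{corollary}
Let $X$ be a toric resolution of $Y$, and fix a K\"ahler class on $X$.
\begin{enumerate}
\item If $c_1(\bfD)=0$, the class contains a complete scalar-flat metric asymptotic to a Ricci-flat cone, whether or not $X$ is crepant.
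\item If $m=3$, the class contains a toric scalar-flat metric asymptotic to a toric cone with Reeb vector on the ray of $b$ if and only if $\mathcal F_b=0$ and $(\Delta_b,u_b)$ is polystable.
\item If $m=3$ and $\mC$ has four facets, at least one such ray exists.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, each assertion reduces to the existence of a toric cscS metric on $N$. In (1) this is the theorem of Futaki, Ono and Wang~\cite{FOW}. In (2) it is Donaldson's theorem on labeled polygons~\cite{Don02,Don09}, in the form given in the introduction of~\cite{Leg}. In (3) it is the existence theorem for four facets in~\cite{Leg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonunique}]
Contracting the zero section of $\mathcal O(-p,-q)$ gives the toric cone over the Wang--Ziller manifold $M^{1,1}_{p,q}$, and the total space is a toric resolution of this cone. For $p>5q$, Legendre~\cite{Leg} found two toric cscS metrics on $M^{1,1}_{p,q}$, compatible with this contact structure, which are not isometric even after a transversal homothety. The two scalar-flat cones they determine are therefore not isometric. Theorem~\ref{main}, applied to each cone, gives the two metrics in any prescribed K\"ahler class.
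\end{proof}

\end{document}
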